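\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ball}{\mathbb B}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\ee}{\mathbf e}
\newcommand{\Id}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ar}{area}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\title{Scaling limit of self-avoiding polygons on the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

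\begin{document}
\maketitle

\begin{abstract}
We consider self-avoiding polygons on an arbitrary regular tessellation of $\HH$. For a polygon chosen uniformly among those of length $n$, we prove that hyperbolic distances divided by $\sqrt n$ converge in law, uniformly over all pairs of points, to a multiple of the metric of the Brownian continuum random tree. In particular, the size exponent is $\nu=1/2$. The same holds when polygons are weighted by $\exp(b\cdot\mathrm{area})$, for every pressure $b$ below a strictly positive threshold. The proof encodes the polygon by a Galton--Watson tree, whose criticality we obtain by cutting the enclosed region along infinite self-avoiding walks.
\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
A self-avoiding polygon is a simple cycle in a graph, and it is the standard lattice model of a ring polymer. Its basic geometric problem is the following: \emph{what does a long, uniformly chosen polygon look like from far away?} On Euclidean planar lattices the predicted answer is a fractal Jordan curve of diameter $n^{3/4}$, related to $\mathrm{SLE}_{8/3}$ \cite{LSW04}.

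We solve this problem for the regular tessellations of the hyperbolic plane. Here the polygon has diameter of order $\sqrt n$, and on that scale it runs around a Brownian tree. No small parameter is involved: the self-avoidance is strict, and the least curved tessellations $\{7,3\}$ and $\{3,7\}$ are included.

\paragraph{The model.}
Let $(p-2)(q-2)>4$, and let $G$ be the graph of the tessellation of $\HH$ (with curvature $-1$) by regular $p$-gons, $q$ of which meet at each vertex. Fix a vertex $o$. We write $\dist$ for the hyperbolic distance, $\Ball_r(x)$ for closed hyperbolic balls, and $d_G$ for the graph distance. Half-planes are closed.

A \emph{polygon} $P$ is a simple cycle of $G$, viewed as a subset of $\HH$. Its length $|P|$ is its number of edges, and $\ar(P)$ is the area that it encloses. Given a \emph{pressure} $b\in\mathbb R$, we put
\begin{equation}
 w(P):=e^{b\ar(P)},\qquad a_n:=\sum_{P\ni o,\ |P|=n}w(P),\qquad \mu=\mu(b):=\limsup_{n\to\infty}a_n^{1/n}.
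\end{equation}
The uniform model is $b=0$. We let $\mu_w$ be the connective constant of $G$, that is, the exponential growth rate of the number of self-avoiding walks from $o$.

A polygon of length $n$ has $2n$ \emph{parametrisations} $\omega\colon[0,n]\to\HH$, which start at a vertex and traverse one edge per unit time at constant speed. Let $\mathbb P_n$ be the probability measure proportional to $w$ on the parametrised polygons of length $n$ with $\omega(0)=o$. If $p$ is even then $G$ is bipartite, and in that case $n$ is always assumed to be even. The proof will show that $\mathbb P_n$ is defined for all large $n$. Our object of interest is
\begin{equation}
 D_\omega(s,t):=n^{-1/2}\dist\big(\omega(ns),\omega(nt)\big),\qquad s,t\in[0,1].
\end{equation}

\subsection{Results}

We work under the condition
\begin{equation}\label{eq:hyp}
 \mu(b)<\mu_w.
\end{equation}
For $b=0$ this holds on every regular tessellation by a theorem of Panagiotis \cite[Theorem~1]{Pan24}. If $l$ is the hyperbolic length of an edge, the isoperimetric inequality gives $0\le\ar(P)\le l|P|$. Hence $0<\mu(b)\le\mu(0)e^{l\max\{b,0\}}$, and \eqref{eq:hyp} holds for all
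\[
 b<b_*:=l^{-1}\log\big(\mu_w/\mu(0)\big),\qquad\text{where }b_*>0.
\]

Let $\ee$ be a normalised Brownian excursion, and put $d_\ee(s,t):=\ee_s+\ee_t-2\min_{[s\wedge t,s\vee t]}\ee$. The \emph{Brownian continuum random tree} \cite{Ald93} is the quotient $\mathcal T_\ee$ of $[0,1]$ by $\{d_\ee=0\}$, equipped with the metric $d_\ee$ and the image of Lebesgue measure.

\begin{theorem}[Scaling limit]\label{thm:main}
Consider any regular tessellation of $\HH$, and let $b=0$ or, more generally, let $b$ satisfy \eqref{eq:hyp}. There is a constant $c_*\in(0,\infty)$ such that the following convergences hold in distribution under $\mathbb P_n$ as $n\to\infty$.
\begin{enumerate}[(a)]
\item In $C([0,1]^2)$ with the uniform norm,
\begin{equation}
 D_\omega\longrightarrow c_*d_\ee .
\end{equation}
\item The vertex set of $\omega$, with the metric $n^{-1/2}\dist$ and the uniform probability measure, converges to $(\mathcal T_\ee,c_*d_\ee)$ in the Gromov--Hausdorff--Prokhorov topology.
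\item The process $n^{-1/2}\dist(o,\omega(n\,\cdot))$ converges to $c_*\ee$ in $C([0,1])$, and
\begin{equation}
 n^{-1/2}\diam(\omega)\longrightarrow c_*\diam(\mathcal T_\ee).
\end{equation}
In particular, the size exponent is $\nu=1/2$.
\end{enumerate}
\end{theorem}

For every $b$, a polygon decomposes exactly into a tree of blocks, and this tree has a Galton--Watson law. That alone does not determine the large-scale geometry. The offspring law could be subcritical, so that one block carries a positive fraction of the length, or it could have infinite variance. Both alternatives have to be excluded.

We exclude them with a differential inequality of tree-graph type, in the spirit of \cite{AN84}. The obstacle is that a polygon may enclose a large ball, and then it has no short cross-cut. We show that such polygons are very rare by cutting them along many rays that look like typical self-avoiding walks. By \eqref{eq:hyp}, a polygon is exponentially unlikely to follow such a ray, so each piece has small weight. Random barriers were introduced for random walks by Gou\"ezel and Lalley \cite{GL13,Gou14}. Here the barriers also serve to close the pieces into smaller polygons.

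This is the only step that uses \eqref{eq:hyp}, and we obtain no scaling limit when that condition fails. The argument also needs planarity, because every ray from an interior point must hit the polygon.

\subsection{Related work}

Swierczak and Guttmann \cite{SG96} studied walks and polygons on non-Euclidean lattices by series expansion. Their data indicated that the two models have different critical points, and that both leave their Euclidean universality classes. Madras and Wu \cite{MW05} proved $\mu(0)<\mu_w$ and ballisticity of the walk for all but finitely many regular tessellations, and Panagiotis \cite{Pan24} removed the exceptions. See \cite{Gri26} for growth rates of polygons on graphs of subexponential growth. We know of no earlier determination of the size exponent or the scaling limit of polygons on any of the tessellations considered here.

Without self-avoidance, Bougerol and Jeulin \cite{BJ99} showed that the radial part of a long Brownian bridge in hyperbolic space converges to $\ee$. Chen and Miermont \cite{CM17} deduced that its range converges to $\mathcal T_\ee$. These results rest on heat kernel formulas that have no counterpart for polygons. For the passage from a critical tree of blocks to a scaling limit we follow the general scheme of \cite{CHK15,PSW16}. Since we have only second moments, we rely on a theorem of Broutin and Marckert \cite{BM14}.

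We also use the fact that a positive fraction of a separated finite subset of $\HH$ lies near the boundary of its convex hull. It is due to Madras and Wu \cite{MW10} and Benjamini and Eldan \cite{BE12}, and was applied to a continuous self-avoiding walk in \cite{BP21}. We use it in the form given by Dickson and Heydenreich \cite[Lemma~5.3]{DH25}.

\paragraph{Connection with vesicles.}
Area-weighted polygons are known as lattice vesicles \cite{FGW91}. On $\Z^2$ any positive pressure inflates the polygon, and $b=0$ is a transition point. Theorem~\ref{thm:main} shows that on $\HH$ the scaling limit is the same, up to a constant, on both sides of $b=0$. Pressurised self-avoiding loops in $\HH$ have also been proposed as a description of Jackiw--Teitelboim gravity at finite cutoff \cite{SY20}. That work mainly concerns large pressure, which our theorem does not cover.

\subsection{Outline of the Paper}

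Section~\ref{sec:blocks} constructs the tree of blocks. It uses Proposition~\ref{prop:buds}, which says that almost all polygons contain a certain pattern linearly many times. Section~\ref{sec:crit} proves that the tree is critical with finite variance, and Section~\ref{sec:limit} deduces Theorem~\ref{thm:main}. The proof of Proposition~\ref{prop:buds} is postponed to Section~\ref{sec:buds}. Two facts about half-planes are recorded in Appendix~\ref{app}.

Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $p,q,b$ unless we say otherwise.

\section{The Block Decomposition}\label{sec:blocks}

Everything in this section holds for all $b\in\mathbb R$.

\subsection{Caps and Walls}

Fix an edge of $G$, let $L$ be its perpendicular bisector, and let $L'$ be the line containing it. The reflections $\mathsf s$ in $L$ and $\mathsf s'$ in $L'$ preserve $G$, and $\rho:=\mathsf s\mathsf s'$ is a half-turn. Let $H$ be one of the half-planes bounded by $L$. The line $L$ can meet an edge only in an endpoint, in its midpoint, or in the whole edge. We therefore allow paths to begin and end at midpoints, and give half-edges length $1/2$.

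Let $\delta$ be the diameter of a face. For a half-plane $H'$, put $H'_\delta:=\{x\in H':\dist(x,\partial H')>\delta\}$, and let $U(H')\subset\inter H'$ be the union of the boundaries of the faces that meet $H'_\delta$. Since $H'_\delta$ is open and connected, any two such faces are joined by a chain of such faces in which neighbours share an edge. So every finite subgraph of $U(H')$ lies in a finite $2$-connected subgraph of $U(H')$.

Now let $H'$ be bounded by $L'$. The connected graph $U(H')$ meets both $U(H)$ and the complement of $H$. It therefore contains a self-avoiding path $\pi_0\subset H$ from a point $\alpha\in L$ to $U(H)$ that meets $L\cup U(H)$ only in its endpoints. The path $\mathsf s'\pi_0$ is disjoint from $\pi_0$, and joins $\beta:=\mathsf s'\alpha=\rho\alpha$ to $U(H)$ in the same way.

\begin{lemma}\label{lem:link}
For every $r$ there is $r'$ with the following property. Every polygon $P\subset H_\delta$ that meets $\Ball_r(\alpha)$ is joined to $\alpha$ and to $\beta$ by two disjoint self-avoiding paths in $H\cap\Ball_{r'}(\alpha)$, which meet $L\cup P$ only in their endpoints.
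\end{lemma}

\begin{proof}
Take a finite $2$-connected subgraph of $U(H)$ that contains the ends of $\pi_0$ and $\mathsf s'\pi_0$ in $U(H)$, and all edges of $U(H)$ meeting $\Ball_r(\alpha)$. It contains an edge of $P\subset U(H)$. By Menger's theorem, $\pi_0$ and $\mathsf s'\pi_0$ extend disjointly in this subgraph until they first hit $P$.
\end{proof}

\begin{definition}
A \emph{cap} is a self-avoiding path $\gamma\subset H$ from $\alpha$ to $\beta$ that meets $L$ only in its endpoints. We let $\ar(\gamma)$ be the area enclosed by $\gamma$ and the segment $[\alpha,\beta]$, and put $w(\gamma):=e^{b\ar(\gamma)}$.
\end{definition}

The points $\alpha,\beta$ are both vertices or both midpoints, so the length $|\gamma|$ of a cap is an integer.

\begin{lemma}\label{lem:sample}
There is a finite family of caps whose differences in length generate a group containing $\gcd(p,2)$.
\end{lemma}

\begin{proof}
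Take a face $f$ deep inside $H$. The faces meeting $f$ form a disc, whose boundary $P\subset H_\delta$ is disjoint from $f$. The vertices of $f$ are joined by edges to distinct vertices of $P$.

Let $u,v$ be vertices that are $j$ steps apart along $\partial f$. Join $\alpha$ and $\beta$ to $P$ by Lemma~\ref{lem:link}, continue disjointly along the cycle $P$ to the chosen neighbours of $u$ and $v$, and step to $u$ and $v$. Either arc of $\partial f$ completes a cap, and the two lengths differ by $p-2j$. Take $j=1$ and $j=2$.
\end{proof}

We call these the \emph{sample caps}. Fix one of them, $\gamma_0$, and put $\ell_0:=|\gamma_0|$. Let $\Delta\ge1$ exceed the diameter of every sample cap.

The symmetry group of the tessellation is finitely generated and linear, hence residually finite. It acts properly and cocompactly, so only finitely many of its conjugacy classes move some point by at most $2\Delta$. It therefore has a normal subgroup $\Gamma_1$ of finite index whose non-trivial elements preserve orientation and move every point by more than $2\Delta$. We work with the orientation-preserving group
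\[
 \Gamma:=\Gamma_1\cup\Gamma_1\rho,
\]
and call the lines $gL$, $g\in\Gamma$, \emph{walls}.

Distinct walls are at distance at least $\Delta$, by a device familiar from \cite{Mil76}. Indeed, if $g\in\Gamma_1$ and $gL\ne L$, then $\mathsf sg\mathsf sg^{-1}$ is a non-trivial element of $\Gamma_1$, and it moves each $x\in gL$ by $2\dist(x,L)$. Consequently a ball of given radius meets a bounded number of walls, and the sample caps meet no wall other than $L$. Note also that $g\in\Gamma$ is determined by $gH$ and $\{g\alpha,g\beta\}$.

\subsection{Buds}

\begin{definition}
A \emph{bud} of a polygon $P$ is an element $g\in\Gamma$ such that $P\cap gH=g\gamma_0$. The number of buds is denoted by $K(P)$.
\end{definition}

A polygon has at most two buds with a given wall. The next proposition is proved in Section~\ref{sec:buds}.

\begin{prop}\label{prop:buds}
There is $\varepsilon>0$ such that, for every vertex $x$ and every $n$,
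\begin{equation}
 \sum_{P\ni x,\ |P|=n,\ K(P)\le\varepsilon n}w(P)\le Ce^{-\varepsilon n}\mu^n .
\end{equation}
\end{prop}

Buds allow us to pass between polygons and caps. For a cap $\gamma$, the polygon $\bar\gamma:=\gamma\cup\rho\gamma_0$ has the bud $\rho$. Conversely, if $g$ is a bud of $P$, then $\rho g^{-1}P=\bar\gamma$ for a unique cap $\gamma$.

Let $\Omega_n$ be the set of $\Gamma$-orbits of parametrised polygons of length $n$, and let $\mathbb Q_n$ be the probability measure on $\Omega_n$ proportional to $w$. The group $\Gamma$ acts freely on directed edges with finitely many orbits, and the full symmetry group is transitive on directed edges. So the total weight of $\Omega_n$ is a constant multiple of $a_n$, and $D_\omega$ has the same law under $\mathbb Q_n$ as under $\mathbb P_n$.

Counting orbits of pairs (parametrised polygon, bud) in two ways gives, for every function $F$ on $\Omega_n$,
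\begin{equation}\label{eq:root}
 \sum_{\omega\in\Omega_n}w(\omega)K(\omega)F(\omega)
 =w(\gamma_0)\sum_{|\gamma|=n-\ell_0}w(\gamma)\sum_{\omega\text{ parametrises }\bar\gamma}F(\omega).
\end{equation}
Put $T_\ell:=\sum_{|\gamma|=\ell}w(\gamma)$. Then
\begin{equation}\label{eq:compare}
 c\,T_{n-\ell_0}\le a_n\le C\,T_{n-\ell_0}+Ce^{-\varepsilon n}\mu^n .
\end{equation}
The first inequality holds because the polygons $\bar\gamma$ are distinct and share a vertex. The second follows from \eqref{eq:root} with $F=1$ and Proposition~\ref{prop:buds}. Thus
\[
 T(z):=\sum_\ell T_\ell z^\ell,\qquad \Pi(z):=\sum_na_nz^n,\qquad \chi(z):=\sum_nna_nz^n
\]
all have radius of convergence $z_c:=1/\mu$.

\subsection{The Tree of Blocks}

\begin{definition}
A \emph{neck} of a cap $\gamma$ is an element $g\in\Gamma$ such that $gH\subset\inter H$ and $\gamma\cap gH=g\gamma'$ for some cap $\gamma'$.
\end{definition}

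The second condition says that $\gamma\cap gL=\{g\alpha,g\beta\}$ and that $\gamma$ meets $\inter gH$. In this case the segment $[g\alpha,g\beta]$ cuts the region enclosed by $\gamma$ in two, and one part is the image under $g$ of the region enclosed by $\gamma'$. Since $g$ preserves orientation, $\gamma$ visits $g\alpha$ before $g\beta$.

Distinct necks have distinct walls, so their half-planes are nested or disjoint. Let $g_1,\dots,g_k$ be the necks with maximal half-planes, in their order along $\gamma$, and write $\gamma\cap g_iH=g_i\gamma_i$. The \emph{block} $B$ of $\gamma$ consists of $g_1,\dots,g_k$ and the $k+1$ paths that make up $\gamma\setminus\bigcup_i\inter g_iH$. We put
\[
 k(B):=k,\qquad m(B):=|\gamma|-\sum_i|\gamma_i|\ge k+1,\qquad w(B):=w(\gamma)\Big/\prod_iw(\gamma_i).
\]
These quantities depend only on $B$. Each sample cap is a block with $k=0$.

\begin{lemma}\label{lem:bij}
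The map $\gamma\mapsto(B;\gamma_1,\dots,\gamma_k)$ is a bijection from caps to blocks $B$ equipped with $k(B)$ arbitrary caps.
\end{lemma}

\begin{proof}
Injectivity is clear. Replacing the $\gamma_i$ by arbitrary caps gives a cap with necks $g_1,\dots,g_k$, because the half-planes $g_iH$ are disjoint. Suppose that $gH\subset\inter H$ is not contained in any $g_iH$. Then $gL$ is disjoint from every $g_iH$, so the replacement does not affect whether $g$ is a neck. Hence the maximal necks are unchanged.
\end{proof}

Iterating the lemma identifies caps with finite plane trees $\tau$ in which each vertex $v$ carries a block $B_v$ and has $k_v:=k(B_v)$ children. We write $m_v:=m(B_v)$, so that $|\gamma|=\sum_vm_v$. The non-root vertices correspond bijectively to the necks $g_v$ of $\gamma$, and for the root we let $g_v$ be the identity. We claim that
\begin{equation}\label{eq:K}
 K(\bar\gamma)=1+\#\{v:B_v=\gamma_0\}.
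\end{equation}
The buds with wall $L$ are $\rho$ and, if $\gamma=\gamma_0$, the identity. Let $g$ be any other bud. Then $gL$ misses $\rho\gamma_0$, so $gL\subset\inter H$. Also $g\gamma_0$ misses $L$, so $\alpha\notin gH$. Thus $gH\subset\inter H$, and $g$ is a neck carrying the cap $\gamma_0$. Conversely, every such neck is a bud.

Lemma~\ref{lem:bij} also gives
\begin{equation}\label{eq:fixed}
 T(z)=\Phi(z,T(z)),\qquad\text{where }\ \Phi(z,t):=\sum_Bw(B)z^{m(B)}t^{k(B)}.
\end{equation}

\begin{lemma}\label{lem:law}
The values $t_c:=T(z_c)$ and $\Pi(z_c)$ are finite, and
\[
 \sP(B):=w(B)z_c^{m(B)}t_c^{k(B)-1}
\]
is a probability measure on blocks with $\sP(k\ge2)>0$. Moreover, there is $\varepsilon'>0$ such that
\begin{equation}\label{eq:tail}
 \sP(m=s,\ k\le\varepsilon's)\le Ce^{-cs}\qquad\text{for all }s.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:buds}, some polygon has three buds. By \eqref{eq:K} some tree has two leaves, so some block $B$ has $k(B)\ge2$. The inequality $T(z)\ge w(B)z^{m(B)}T(z)^{k(B)}$ bounds $T(z)$ as $z\uparrow z_c$. Hence $t_c<\infty$, and $\Pi(z_c)<\infty$ by \eqref{eq:compare}. Equation \eqref{eq:fixed} at $z_c$ shows that $\sP$ has mass one.

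Given a block $B$ with $(m,k)=(s,j)$, take all $\gamma_i=\gamma_0$ and form $\bar\gamma$. This polygon determines $B$ and passes through a fixed vertex. It has length $s+(j+1)\ell_0$, weight $w(B)w(\gamma_0)^{j+1}$, and at most $j+2$ buds. For large $s$ and $j\le\varepsilon s/2$, Proposition~\ref{prop:buds} gives $\sP(m=s,k=j)\le C^{j+1}e^{-\varepsilon s}$. Sum over $j\le\varepsilon's$ with $\varepsilon'$ small.
\end{proof}

We also write $\sP$ for the law of the Galton--Watson tree with independent blocks of law $\sP$. Since $\sum_v(k_v-1)=-1$ in every finite tree,
\begin{equation}\label{eq:GW}
 \sP(\gamma)=w(\gamma)z_c^{|\gamma|}/t_c .
\end{equation}

\section{Criticality of the Block Tree}\label{sec:crit}

In this section and the next we assume \eqref{eq:hyp}.

\begin{prop}\label{prop:crit}
We have $\sE k=1$, $\sigma^2:=\operatorname{Var}(k)\in(0,\infty)$, and $\sE m^2<\infty$.
\end{prop}

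\subsection{The Differential Inequality}

For an integer $N\ge1$, let $\Pi_N$ and $\chi_N$ be the polynomials obtained by restricting $\Pi$ and $\chi$ to polygons that enclose at most $N$ faces. This truncation survives the cutting of a polygon through its interior, and it lets us work slightly beyond $z_c$.

\begin{lemma}\label{lem:diff}
There are $0<z_0<z_c<z_1$ with the following property. For every $A\ge1$ there is $C_A$ such that
\begin{equation}
 \chi_N'(z)\le C_A\,\chi_N(z)^3
\end{equation}
whenever $N\ge1$, $z\in[z_0,z_1]$ and $\Pi_N(z)\le A$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Suppose that $\chi(z_c)<\infty$, and take $A=\chi(z_c)+1$. As $z$ increases from $z_c$, we have $\chi_N'\le C_AA^3$ for as long as $\chi_N\le A$ and $z\le z_1$, because $\Pi_N\le\chi_N$. So $\chi_N(z)\le A$ at some $z>z_c$ that does not depend on $N$. This contradicts the definition of $z_c$, and hence $\chi(z_c)=\infty$.

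Next take $A=\Pi(z_c)+1$ and let $N\to\infty$. This gives $\chi'\le C\chi^3$ on $[z_0,z_c)$. By \eqref{eq:compare}, as $z\uparrow z_c$,
\begin{equation}\label{eq:T}
 T'(z)\to\infty\qquad\text{and}\qquad T''(z)\le CT'(z)^3 .
\end{equation}
All series in \eqref{eq:fixed} have non-negative coefficients. Differentiating at $z<z_c$, we obtain
\[
 T'(1-\Phi_t)=\Phi_z>0,\qquad T''(1-\Phi_t)\ge\Phi_{tt}\,(T')^2,
\]
where the derivatives of $\Phi$ are evaluated at $(z,T(z))$. By monotone convergence, $\Phi_t\to\sE k$, $\Phi_z\to t_c\sE m/z_c$ and $\Phi_{tt}\to\sE[k(k-1)]/t_c$ as $z\uparrow z_c$.

The first relation gives $\sE k\le1$. Then $\sE m<\infty$ by \eqref{eq:tail}, so $\Phi_z$ stays bounded, and $T'\to\infty$ forces $\sE k=1$. The two relations together give $\Phi_{tt}\le\Phi_zT''/(T')^3$, which is bounded by \eqref{eq:T}. Thus $\sE k^2<\infty$, and $\sE m^2<\infty$ by \eqref{eq:tail}. Finally, $\sigma>0$ because $\sP(k=0)>0$.
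\end{proof}

It remains to prove Lemma~\ref{lem:diff}. We use $M\ge3$ rays, where $M$ is chosen at the end. Constants $C_M$ may depend on $M$. Constants $c,C$ do not, and neither kind depends on $N$ or $z$.

\subsection{Barriers}

\begin{lemma}\label{lem:rays}
There is $\lambda>\mu$ with the following property. For every $M$ there are an integer $R_0$ and independent random infinite self-avoiding walks $\zeta^1,\dots,\zeta^M$ such that:
\begin{enumerate}[(i)]
\item each $\zeta^i$ starts at a deterministic vertex of $\{x:d_G(o,x)\le R_0\}$, and after time $0$ the walks avoid this ball and one another;
\item $\mathbf P(\zeta^i[0,s]=\pi)\le C_M\lambda^{-s}$ for every path $\pi$ and all $s$;
\item $d_G(o,\zeta^i_s)\ge cs-C_M$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two known results. First, by \cite[Theorem~3]{Pan24} there is $c_1>0$ such that, for large $s$, a uniform $s$-step self-avoiding walk from $o$ ends within graph distance $c_1s$ of $o$ with probability at most $e^{-c_1s}$. Fix $\lambda$ with $\max\{\mu,e^{-c_1}\mu_w\}<\lambda<\mu_w$.

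Second, Furstenberg's theorem \cite[Theorem~3.8]{LP16} says that the branching number of a subperiodic tree equals its growth rate. The tree of self-avoiding walks from $o$ is subperiodic with growth rate $\mu_w$. It therefore carries a non-zero flow that is at most $\lambda^{-s}$ on each edge at level $s$. Normalising this flow gives a random infinite self-avoiding walk $\zeta$ with $\mathbf P(\zeta[0,s]=\pi)\le C\lambda^{-s}$.

By the Borel--Cantelli lemma, almost surely $d_G(o,\zeta_s)\ge c_1s$ for all large $s$. The metrics $d_G$ and $\dist$ are comparable on vertices, so the angles under which the steps of $\zeta$ are seen from $o$ decay exponentially. Hence $\zeta$ converges to an ideal point. In particular there is a deterministic half-plane $H'$ that, with positive probability, contains all but finitely many vertices of $\zeta$.

By Lemma~\ref{lem:fit}(a), choose $g_1,\dots,g_M\in\Gamma$ such that the $g_iH'$ are disjoint. Take independent walks distributed as $g_i\zeta$. For large $R_0$, with positive probability the $i$th walk has the following properties: it starts in the graph ball of radius $R_0$, all its vertices outside that ball lie in $g_iH'$, and its $s$th vertex is at graph distance at least $c_1s-R_0$ from $o$ for all $s$. Condition it on this event. Condition it further on a possible initial segment up to its last visit to the ball, and delete that segment. The resulting walks satisfy (i)--(iii).
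\end{proof}

Fix $\lambda^{-1}<z_0<z_c<z_1$ and $\theta$ with $(z_0\lambda)^{-1}<\theta<1$. Let $\cB_0$ be a spanning tree of the graph ball of radius $R_0$. Then $\cB:=\cB_0\cup\zeta^1\cup\dots\cup\zeta^M$ is a tree. We write $\cB[x,y]$ for its path from $x$ to $y$. Put $|x|:=s$ if $x=\zeta^i_s$, and $|x|:=0$ on $\cB_0$.

Fix $N$ and $z\in[z_0,z_1]$, and abbreviate $\Sigma_0:=\Pi_N(z)$ and $\Sigma_1:=\chi_N(z)$. For a self-avoiding path $\pi$ and $j\in\{0,1\}$, define
\[
 Z_j(\pi):=\sum_{Q\supset\pi}|Q|^j\,w(Q)\,z^{|Q|-|\pi|},
\]
where $Q$ ranges over polygons enclosing at most $N$ faces. If $\pi'$ is a subpath of $\pi$, possibly a single vertex, then
\begin{equation}\label{eq:crude}
 Z_j(\pi)\le C^{|\pi|-|\pi'|}Z_j(\pi'),\qquad\text{and in particular}\qquad Z_j(\pi)\le C^{|\pi|}\Sigma_j .
\end{equation}
Along a suitable tree $\cB$, this growth is replaced by decay.

\begin{lemma}\label{lem:barrier}
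There is a realisation of $\cB$, depending on $N$ and $z$ and satisfying (i) and (iii), such that for $j\in\{0,1\}$, all $i$, and all $y\in\zeta^i$,
\begin{align}
 Z_j(\cB[x,y])&\le C_M\,\theta^{|x|+|y|}\,\Sigma_j &&\text{if $x$ lies in $\cB_0$ or on another ray,}\label{eq:bar1}\\
 Z_j(\cB[x,y])&\le C_M\,C^{|x|}\theta^{|y|}\,\Sigma_j &&\text{if $x\in\zeta^i$ and $|x|\le|y|$.}\label{eq:bar2}
\end{align}
\end{lemma}

\begin{proof}
Let $y=\zeta^i_t$. First let $x=\zeta^{i'}_s$ with $i'\ne i$, or let $x$ be a fixed vertex of $\cB_0$ and $s=0$. The path $\cB[x,y]$ has a deterministic length between $s+t$ and $s+t+C_M$. It visits the deterministic vertex $\zeta^i_0$ exactly $t$ steps before its end. A given polygon through $\zeta_0^i$ contains at most two paths of this form. By (ii) and independence, each of them equals $\cB[x,y]$ with probability at most $C_M\lambda^{-s-t}$. Hence
\[
 \mathbf EZ_j(\cB[x,y])\le C_M(z_0\lambda)^{-s-t}\Sigma_j .
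\]
Now let $x=\zeta^i_s$ with $s\le t$. Sum over the at most $q^s$ values of $\zeta^i[0,s]$, and then over the polygons through $x$. Each polygon allows at most two values of $\zeta^i[0,t]$, so
\[
 \mathbf EZ_j(\cB[x,y])\le C_M\,q^s\lambda^{-t}z^{s-t}\Sigma_j\le C_M(qz_1)^s(z_0\lambda)^{-t}\Sigma_j .
\]
Divide the variables of the first kind by $\theta^{s+t}\Sigma_j$, and those of the second kind by $C^s\theta^t\Sigma_j$ with $C=2\max\{1,qz_1\}$. The sum of all these ratios has expectation at most $C_M$. So it is at most $C_M$ with positive probability.
\end{proof}

\subsection{Cutting a Marked Polygon}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Fix $\cB$ as in Lemma~\ref{lem:barrier}, and suppose that $\Sigma_0\le A$. Write $\widehat P$ for the closed disc bounded by $P$.

\medskip\noindent\textbf{Step 1: choosing a centre.}
A \emph{marked polygon} is a polygon $P$, enclosing at most $N$ faces, with a set of three marked edges. Its weight is $w(P)z^{|P|}$. Deleting the marked edges splits the vertices of $P$ into three non-empty intervals $I_1,I_2,I_3$.

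Colour each vertex $u$ of $\widehat P$ with an index $j$ for which $d_G(u,I_j)=d_G(u,P)$. Triangulate each face by diagonals. Sperner's lemma then gives a face $f\subset\widehat P$ with vertices $u_1,u_2,u_3$ such that
\begin{equation}\label{eq:centre}
 d_G(u_j,I_j)=d_G(u_j,P),\qquad j=1,2,3.
\end{equation}
We call every vertex of every face $f\subset\widehat P$ with this property a \emph{centre}. Let $W$ be the total weight of the marked polygons that have $o$ as a centre.

The symmetry group acts transitively on vertices with finite stabilisers, so the mass transport principle applies. Let each marked polygon send mass $w(P)z^{|P|}/|P|$ from each of its vertices to each of its centres. Since $\binom n3\ge n^3/27$, we obtain
\begin{equation}\label{eq:W}
 z\chi_N'(z)\le27\,W.
\end{equation}

For a marked polygon with centre $o$, put $R:=d_G(o,P)$, and choose a face $f\ni o$ as in \eqref{eq:centre}. Let $Y$ be the union of $\partial f$ and of shortest paths from $u_j$ to $I_j$, ending at $x_j\in I_j$. These paths meet $P$ only at their ends. So $Y$ is a connected subgraph of $\widehat P$ that contains $o$ and has at most $3R+4p$ edges. Given $R$, there are at most $C^{R+1}$ possibilities for $Y$.

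\medskip\noindent\textbf{Step 2: cutting along a tree.}
Let $S\subset\widehat P$ be a subtree of $G$ that contains $x_1,x_2,x_3$. The vertices of $S\cap P$ cut $P$ into arcs, and the marked edges lie in three different arcs. For an arc $J$, let $\pi_J$ be the path in $S$ between its endpoints. Unless $J=\pi_J$ is a single edge, $Q_J:=J\cup\pi_J$ is a polygon in $\widehat P$, and so it encloses at most $N$ faces.

Orient $P$ anticlockwise, and orient $Q_J$ as $J$. Then $Q_J$ is anticlockwise too, since it lies in $\widehat P$ and shares an edge with $P$. The paths $\pi_J$ concatenate to a closed walk in a tree, so the winding numbers of the $Q_J$ add up to that of $P$. Hence $\ar(P)=\sum_J\ar(Q_J)$.

Now prescribe the list of paths $\pi_J$, and which three of them belong to marked arcs. The marked polygons that produce this list have total weight at most
\begin{equation}\label{eq:product}
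 \prod_{J\text{ marked}}Z_1(\pi_J)\prod_{J\text{ unmarked}}Z_0(\pi_J),
\end{equation}
where $z$ is to be added to any factor for which $\pi_J$ is a single edge.

If $R\le R_0+p$, we let $S$ be a spanning tree of $Y$. There are at most $C_M$ lists, each consisting of at most $C_M$ paths of length at most $C_M$. A single face shows that $\Sigma_1\ge c$. So by \eqref{eq:crude}, these marked polygons contribute at most $C_MA^{C_M}\Sigma_1^3$ to $W$.

\medskip\noindent\textbf{Step 3: large $R$.}
Let $R>R_0+p$. Then $\cB_0$ and $\partial f$ lie strictly inside $P$. Stop each ray at its first vertex $y_i=\zeta^i_{s_i}$ on $P$, and note that $s_i\ge R-R_0$. This gives a tree $\cB'\subset\widehat P$. Extend it to a spanning tree $S$ of $\cB'\cup Y$ by adding edges of $Y$.

The vertices of $S\cap P$ are $y_1,\dots,y_M$ and $x_1,x_2,x_3$, where some $x_j$ may coincide with some $y_i$. No edge of $S$ has both ends on $P$, so no $\pi_J$ is a single edge. Given $R$ and $s_1,\dots,s_M$, there are at most $C_MC^R$ choices for $Y$, the added edges, the points $x_j$ and the list.

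By Lemma~\ref{lem:rays}(iii), every vertex $x\in Y\cap\cB'$ has $|x|\le CR+C_M$. We bound the factors of \eqref{eq:product} according to how many ends of $J$ belong to $\{y_1,\dots,y_M\}$.
\begin{itemize}
\item If the ends are $y_i$ and $y_{i'}$, then $\pi_J=\cB[y_i,y_{i'}]$. By \eqref{eq:bar1}, $Z_j(\pi_J)\le C_M\theta^{s_i+s_{i'}}\Sigma_j$.
\item If $y_i$ is the only such end, then $\pi_J$ is a path in $Y$ followed by $\cB[x,y_i]$ for some $x\in Y\cap\cB'$. By \eqref{eq:crude}--\eqref{eq:bar2}, $Z_j(\pi_J)\le C_MC^R\theta^{s_i}\Sigma_j$.
\item If there is no such end, then $\pi_J$ consists of edges of $Y$ and at most one path $\cB[x,x']$ with $x,x'\in Y\cap\cB'$. So $|\pi_J|\le CR+C_M$, and $Z_j(\pi_J)\le C_MC^R\Sigma_j$ by \eqref{eq:crude}.
\end{itemize}
There are at most $M+3$ arcs, and at most six are of the last two kinds. Each $y_i$ is an end of two arcs. The contribution to $W$ is therefore at most
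\[
 C_MA^M\Sigma_1^3\sum_{R>R_0}C^R\Big(\sum_{s\ge R-R_0}\theta^{2s}\Big)^M
 \le C_MA^M\Sigma_1^3\sum_{R\ge0}\big(C\theta^{2M}\big)^R .
\]
Here $C$ and $\theta$ do not depend on $M$, so we may choose $M$ with $C\theta^{2M}<1$. Together with Step~2 and \eqref{eq:W}, this proves the lemma.
\end{proof}

\section{The Scaling Limit}\label{sec:limit}

Put $\ell:=n-\ell_0$ and $\sP_\ell:=\sP(\,\cdot\mid|\gamma|=\ell)$. By \eqref{eq:GW}, this is the law proportional to $w$ on caps of length $\ell$. The symbols $o_\sP$ and $O_\sP$ refer to $\sP_\ell$ as $n\to\infty$.

Let $v_1,\dots,v_{\cN}$ be the vertices of $\tau$ in depth-first order. We now write $|v|$ for the height of a vertex, $d_\tau$ for the distance in $\tau$, and $u\prec v$ if $u$ is a strict ancestor of $v$. Put $\bar m:=\sE m$.

\subsection{Conditioning on the Length}

\begin{lemma}\label{lem:cond}
For large $n$ we have $\sP(|\gamma|=\ell)\ge c\ell^{-3/2}$. If $f$ is a function of a block with $\sE|f|<\infty$, then
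\begin{equation}\label{eq:lln}
 \max_{i\le\cN}\Big|\sum_{i'\le i}f(B_{v_{i'}})-i\,\sE f\Big|=o_\sP(\ell).
\end{equation}
\end{lemma}

\begin{proof}
Take $j$ independent blocks, and let $S_j$ be the sum of their vectors $(m,k)$. If the second coordinate of $S_j$ is $j-1$, the cycle lemma says that exactly one of the $j$ cyclic shifts is the depth-first list of a tree. So for every event $E$ invariant under cyclic shifts,
\begin{equation}\label{eq:cycle}
 \sP(\cN=j,\ |\gamma|=\ell,\ E)=\frac1j\,\sP\big(S_j=(\ell,j-1),\ E\big).
\end{equation}

Let $\Lambda\subset\Z^2$ be the group generated by differences of points in the support of $(m,k)$. It contains $(\gcd(p,2),0)$ by Lemma~\ref{lem:sample}. It also contains a vector with non-zero second coordinate, so its index $\iota$ is finite. The lattice local limit theorem for vectors with finite second moments \cite[Theorem~22.1]{BR76} gives
\begin{equation}\label{eq:llt}
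 \sup_x\sP(S_j=x)\le C/j .
\end{equation}
It also gives $\sP(S_j=x)\ge c/j$ for large $j$, if $x\in j(\ell_0,0)+\Lambda$ and $|x-j(\bar m,1)|\le\sqrt j$.

For $j\equiv1\pmod\iota$, our parity convention yields
\[
 (\ell,j-1)-j(\ell_0,0)=(n-2\ell_0,0)+(j-1)(-\ell_0,1)\in\Lambda .
\]
The lower bound thus applies to $x=(\ell,j-1)$ for at least $c\sqrt\ell$ values of $j$, all of order $\ell$. Summing \eqref{eq:cycle} proves the first claim.

For the second claim, split the $j$ blocks into two halves. If $S_j=(\ell,j-1)$, the total length in one half deviates from its mean by at least $|\ell-j\bar m|/2$. Apply Chebyshev's inequality to this half and \eqref{eq:llt} to the other. We get $\sP(S_j=(\ell,j-1))\le C(\ell-j\bar m)^{-2}$, and for $j=1$ this follows from Chebyshev's inequality alone. By \eqref{eq:cycle}, for $A\ge1$,
\begin{equation}\label{eq:window}
 \sP_\ell\big(|\ell-\cN\bar m|>A\sqrt\ell\,\big)\le C/A+C\ell^{-1/2}\log\ell .
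\end{equation}
Fix $\eta>0$. Let $E$ be the event that the sum of $f-\sE f$ over some cyclic interval exceeds $\eta j$ in modulus. On $E$, some partial sum within one of the halves exceeds $\eta j/8$ in modulus. This has probability $o(1)$ by the strong law of large numbers. Applying \eqref{eq:llt} to the other half shows that \eqref{eq:cycle} is $o(j^{-2})$. The values of $j$ with $|\ell-j\bar m|\le A\sqrt\ell$ therefore contribute $o(1)$ to $\sP_\ell(E)$. Now let $A\to\infty$ in \eqref{eq:window}, and recall that $\cN\le\ell$.
\end{proof}

Taking $f=m$, $f=m^2$ and $f=\Id_{\{B=\gamma_0\}}$, and using \eqref{eq:K}, we get
\begin{equation}\label{eq:cons}
 \cN=\frac{\ell}{\bar m}+o_\sP(\ell),\qquad
 \max_vm_v=o_\sP(\sqrt\ell),\qquad
 K(\bar\gamma)=\frac{\sP(B=\gamma_0)}{\bar m}\,\ell+o_\sP(\ell).
\end{equation}

We next use the following theorem of Broutin and Marckert \cite[Theorem~3]{BM14}. Consider uniform plane trees with prescribed degree sequences and with $\cN\to\infty$ vertices. Suppose that the largest degree is $o(\sqrt{\cN})$. Suppose also that the empirical offspring law converges, together with its second moment, to a law with mean $1$ and variance $\sigma^2\in(0,\infty)$. Then, in distribution for the uniform norm and with $i=\max\{1,\lceil\cN t\rceil\}$,
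\begin{equation}\label{eq:BM}
 \cN^{-1/2}\Big(|v_i|,\ \sum_{i'<i}(k_{v_{i'}}-1)\Big)_{t\in[0,1]}\longrightarrow\Big(\frac2\sigma\,\ee,\ \sigma\ee\Big).
\end{equation}

Under $\sP_\ell$, the probability of a plane tree depends only on its degree sequence. By Proposition~\ref{prop:crit}, \eqref{eq:lln} and \eqref{eq:cons}, the hypotheses above hold in probability. Conditioning on the degree sequence, we conclude that \eqref{eq:BM} holds under $\sP_\ell$. In particular $\max_v|v|=O_\sP(\sqrt\ell)$.

The sum in \eqref{eq:BM} counts the children of strict ancestors of $v_i$ that lie to the right of its ancestral line. By \eqref{eq:BM}, this number is $\sigma^2|v_i|/2+o_\sP(\sqrt\ell)$ uniformly in $i$. The mirror image of the plane tree has the same law, so the same is true on the left. Adding the two counts gives
\begin{equation}\label{eq:ksum}
 \max_v\Big|\sum_{u\prec v}k_u-(1+\sigma^2)|v|\Big|=o_\sP(\sqrt\ell).
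\end{equation}

\subsection{Hyperbolic Distances}

For $v\in\tau$, put $x_v:=g_v\alpha$, $L_v:=g_vL$ and $H_v:=g_vH$.

\begin{lemma}\label{lem:dist}
There is $\kappa\in[1,\infty)$ such that
\begin{equation}
 \max_{v,v'}\big|\dist(x_v,x_{v'})-\kappa\,d_\tau(v,v')\big|=o_\sP(\sqrt\ell).
\end{equation}
\end{lemma}

We prepare the proof with a description of ancestral lines. Since $\sE k=1$, the formula $\hat\sP(B,i):=\sP(B)$ defines a probability measure on pairs $\xi=(B,i)$ with $1\le i\le k(B)$. It satisfies $\hat\sE k=1+\sigma^2$ and $\hat\sE m=\sE[km]<\infty$. We also write $\hat\sP$ for the law of independent pairs.

A vertex $v$ at height $j$ determines pairs $\xi_1,\dots,\xi_j$, which record the blocks of its strict ancestors and the children that lead to $v$. If $h_s\in\Gamma$ is the neck selected by $\xi_s$, then $g_v=h_1\cdots h_j$. By the branching property, the $\sP$-expected number of vertices at height $j$ whose sequence lies in a set $E$ is $\hat\sP(E)$.

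\begin{lemma}\label{lem:spine}
Let $F$ be a function of $J$ pairs such that $\hat\sE e^{a|F|}<\infty$ for some $a>0$. With $\sP_\ell$-probability tending to one, for every vertex $v$ and all integers $r,s\ge0$ with $r+sJ\le|v|$,
\[
 \Big|\sum_{i=0}^{s-1}F(\xi_{r+iJ+1},\dots,\xi_{r+iJ+J})-s\,\hat\sE F\Big|\le\ell^{1/3}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:BM}, we may restrict to heights at most $\ell^{3/5}$. For given $|v|$, $r$ and $s$, Bernstein's inequality bounds the $\sP$-expected number of offending vertices by $2\exp(-c_F\ell^{1/15})$. The union bound and the conditioning on $|\gamma|=\ell$ cost only powers of $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dist}]
\textbf{Step 1: geometry.}
The paths of a block and the segments $[g_i\alpha,g_i\beta]$ form a connected set of hyperbolic length at most $Cm$. Hence
\begin{equation}\label{eq:diam}
 \text{the part of $\gamma$ that belongs to the block of $v$ lies in }\Ball_{Cm_v}(x_v).
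\end{equation}
This part includes the points $x_{v'}$ for the children $v'$ of $v$.

Let $u\prec v$. Let $u^+$ be the child of $u$ in the direction of $v$, and let $v^-$ be the parent of $v$. We claim that
\begin{equation}\label{eq:walls}
 \dist(L_u,L_v)\le\dist(x_u,x_v)\le\dist(L_u,L_v)+C(m_u+m_{v^-}).
\end{equation}
The half-plane $H_{u^+}$ contains $L_v$ and $x_{u^+}$, and is at distance at least $1$ from $L_u$. By Lemma~\ref{lem:proj}, its projection to $L_u$ has bounded diameter. Projections do not increase distances, so the common perpendicular of $L_u$ and $L_v$ starts within $Cm_u$ of $x_u$. In the same way, projecting the half-plane opposite to $H_{v^-}$ onto $L_v$ shows that it ends within $Cm_{v^-}$ of $x_v$. This proves \eqref{eq:walls}.

Along an ancestral line, $\dist(x_u,x_v)$ is subadditive. The quantity $\dist(L_u,L_v)$ is superadditive, because the half-planes are nested. By subadditivity and \eqref{eq:walls}, the limits
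\[
 \kappa:=\lim_{J\to\infty}\frac1J\hat\sE\dist(\alpha,h_1\cdots h_J\alpha)=\lim_{J\to\infty}\frac1J\hat\sE\dist(L,h_1\cdots h_JL)
\]
exist, agree and are finite. The separation of the walls gives $\kappa\ge1$.

\medskip\noindent\textbf{Step 2: lower bound.}
Fix $\eta\in(0,1)$. Choose $J$ and $A$ such that $F:=\min\{A,\dist(L,h_1\cdots h_JL)\}$ has mean at least $(\kappa-\eta)J$. By superadditivity and Lemma~\ref{lem:spine}, uniformly over $u\preceq v$,
\begin{equation}\label{eq:lower}
 \dist(L_u,L_v)\ge(\kappa-\eta)(|v|-|u|)-o_\sP(\sqrt\ell).
\end{equation}

\medskip\noindent\textbf{Step 3: upper bound.}
Choose $J$ with $\hat\sE\dist(\alpha,h_1\cdots h_J\alpha)\le(\kappa+\eta)J$. Let $F$ equal this distance if all $J$ blocks have $m\le A$, and let $F=0$ otherwise. Split the line from $u$ to $v$ into stretches of $J$ steps and a shorter remainder. By Lemma~\ref{lem:spine}, \eqref{eq:diam} and \eqref{eq:cons}, uniformly over $u\preceq v$,
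\[
 \dist(x_u,x_v)\le(\kappa+\eta)(|v|-|u|)+CJ\sum_{u'\prec v}m_{u'}\Id_{\{m_{u'}>A\}}+o_\sP(\sqrt\ell).
\]
To control the large blocks, note that
\[
 m\Id_{\{m>A\}}\le\phi_A:=\frac k{\varepsilon'}\Id_{\{k>\varepsilon'A\}}+m\Id_{\{m>A,\ k\le\varepsilon'm\}} .
\]
By \eqref{eq:tail}, the function $\phi_A-k/\varepsilon'$ has an exponential moment under $\hat\sP$. Lemma~\ref{lem:spine} and \eqref{eq:ksum} therefore give
\[
 \sum_{u'\prec v}\phi_A(B_{u'})=|v|\,\hat\sE\phi_A+o_\sP(\sqrt\ell)
\]
uniformly in $v$. By dominated convergence, $\hat\sE\phi_A\to0$ as $A\to\infty$. For large $A$ we thus have, uniformly over $u\preceq v$,
\begin{equation}\label{eq:upper}
 \dist(x_u,x_v)\le\kappa(|v|-|u|)+2\eta|v|+o_\sP(\sqrt\ell).
\end{equation}

\medskip\noindent\textbf{Step 4: arbitrary pairs.}
The height of $\tau$ is $O_\sP(\sqrt\ell)$ and $\eta$ is arbitrary. So \eqref{eq:lower} and \eqref{eq:upper} prove the lemma for pairs in which one vertex is an ancestor of the other.

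For any other pair $v,v'$, let $u$ be the last common ancestor, and let $u_1,u_2$ be its children in the directions of $v,v'$. Since $H_{u_1}$ and $H_{u_2}$ are disjoint,
\[
 \dist(L_{u_1},L_v)+\dist(L_{u_2},L_{v'})\le\dist(x_v,x_{v'})\le\dist(x_u,x_v)+\dist(x_u,x_{v'}).
\]
Applying \eqref{eq:lower} and \eqref{eq:upper} once more completes the proof.
\end{proof}

\subsection{From Caps to Polygons}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parametrise the cap $\gamma$ by $[0,\ell]$. Let $s_i$ be the time at which it visits $x_{v_i}$, and put $s_{\cN+1}:=\ell$ and $|v_{\cN+1}|:=0$. By time $s_i$ the cap has traversed the blocks of $v_1,\dots,v_{i-1}$, except for parts of the blocks of ancestors of $v_i$, and nothing else. Hence
\[
 0\le\sum_{i'<i}m_{v_{i'}}-s_i\le\max_v|v|\cdot\max_vm_v=o_\sP(\ell).
\]
By \eqref{eq:lln}, it follows that $s_i=\bar m\,i+o_\sP(\ell)$ uniformly in $i$.

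During $[s_i,s_{i+1}]$ the cap stays in the blocks of vertices $u\preceq v_i$ with $|u|\ge|v_{i+1}|-1$. The limit in \eqref{eq:BM} is continuous and vanishes at $1$, so these vertices satisfy $d_\tau(u,v_i)=o_\sP(\sqrt\ell)$ uniformly. By Lemma~\ref{lem:dist}, \eqref{eq:diam} and \eqref{eq:cons}, this part of the cap lies within distance $o_\sP(\sqrt\ell)$ of $x_{v_i}$.

In any plane tree, for $i\le i'$, the distance $d_\tau(v_i,v_{i'})$ differs by at most $2$ from $|v_i|+|v_{i'}|-2\min_{i\le j\le i'}|v_j|$. Combining these facts with Lemma~\ref{lem:dist}, \eqref{eq:cons} and \eqref{eq:BM}, we find that under $\sP_\ell$
\begin{equation}\label{eq:cap}
 \Big(\ell^{-1/2}\dist\big(\gamma(\ell s),\gamma(\ell t)\big)\Big)_{s,t\in[0,1]}\longrightarrow c_*d_\ee,
 \qquad c_*:=\frac{2\kappa}{\sigma\sqrt{\bar m}} .
\end{equation}

Let $\mathbb Q_n'$ be the probability measure on $\Omega_n$ proportional to $Kw$. By \eqref{eq:root}, it is obtained by sampling $\gamma$ from $\sP_\ell$ and parametrising $\bar\gamma$ from a uniform vertex in a uniform direction. Adding the fixed arc $\rho\gamma_0$ does not affect \eqref{eq:cap}. The law of $d_\ee$ is invariant under time reversal, and under shifting both arguments by the same amount modulo $1$ \cite[Proposition~4.9]{MM06}. Hence $D_\omega\to c_*d_\ee$ under $\mathbb Q_n'$.

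It remains to remove the bias. By \eqref{eq:cons}, $K/n$ converges in $\mathbb Q'_n$-probability to a positive constant. We may decrease $\varepsilon$ in Proposition~\ref{prop:buds} so that it is smaller than this constant. The density of $\mathbb Q_n(\,\cdot\mid K>\varepsilon n)$ with respect to $\mathbb Q_n'$ is proportional to $(n/K)\Id_{\{K>\varepsilon n\}}$. This function is bounded and converges in probability to a positive constant, so the total variation distance between the two measures tends to zero.

Finally, $a_n\ge cn^{-3/2}\mu^n$ by \eqref{eq:compare}, \eqref{eq:GW} and Lemma~\ref{lem:cond}. Proposition~\ref{prop:buds} thus gives $\mathbb Q_n(K\le\varepsilon n)\le Cn^{3/2}e^{-\varepsilon n}\to0$. This proves (a).

For (b), realise the convergence in (a) almost surely, and match $\omega(\lfloor nt\rfloor)$ with the image of $t$ in $\mathcal T_\ee$. The distortion of this correspondence tends to zero. Lebesgue measure on $[0,1]$ induces a coupling of the two measures that is supported on it. Part (c) follows from (a) by taking $s=0$, and by taking the maximum over $s$ and $t$.
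\end{proof}

\section{Buds: Proofs}\label{sec:buds}

We now supply the proof of Proposition~\ref{prop:buds}. The convex hull provides linearly many places where a bud can be grown, and a counting argument in the manner of Kesten \cite{Kes63} does the rest. Fix $r_0>0$ smaller than half the least distance between two vertices. The first lemma is known \cite{MW10,BE12}, and we include the short argument of \cite[Lemma~5.3]{DH25}.

\begin{lemma}\label{lem:hull}
At least $c|P|$ vertices of any polygon $P$ lie within distance $r_0$ of $\partial\conv(P)$.
\end{lemma}

\begin{proof}
Let $n'$ be the number of these vertices. They include all corners of $\conv(P)$, so the hull is a union of fewer than $n'$ triangles, each of area at most $\pi$. The balls of radius $r_0$ around the other vertices of $P$ are disjoint and lie in the hull. Hence $(|P|-n')\ar(\Ball_{r_0})\le\pi n'$.
\end{proof}

\begin{lemma}\label{lem:handles}
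There is $r<\infty$ with the following property. For every polygon $P$ there are at least $c|P|$ triples $(g_i,J_i,J_i')$, where $g_i\in\Gamma$, $J_i$ is an arc of $P$, and $J_i'$ is a self-avoiding path with the same endpoints as $J_i$ and otherwise disjoint from $P$, such that:
\begin{enumerate}[(i)]
\item $J_i\cup J_i'\subset\Ball_r(g_i\alpha)$, and these balls are pairwise disjoint;
\item $J_i'\cap g_iH=g_i\gamma_0$, and $g_iH$ is disjoint from $P$ and from $J'_{i'}$ for all $i'\ne i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_i$ be a vertex as in Lemma~\ref{lem:hull}. Take a point $y_i\in\partial\conv(P)$ within $r_0$ of $x_i$, and a supporting line $L_i$ of the hull at $y_i$. Move from $y_i$ a distance $\delta+1$ along the outward normal to $L_i$. Let $H_i$ be the half-plane beyond the point reached, with boundary perpendicular to this normal. By Lemma~\ref{lem:fit}(b), there is $g_i\in\Gamma$ with $g_iH\subset H_i$ and $\dist(g_i\alpha,x_i)\le C$.

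Lemma~\ref{lem:link} applies to $\rho g_i^{-1}P\subset H_\delta$. It gives two disjoint paths from $g_i\alpha$ and $g_i\beta$ to $P$, which meet $g_iH\cup P$ only in their endpoints. Together with $g_i\gamma_0$ they form a path $J_i'\subset\Ball_{r_1}(x_i)$, where $r_1$ is a constant.

A point of $H_i$ within $r_1$ of $P$ is within $r_1$ of $L_i$. By Lemma~\ref{lem:proj}, it lies in $\Ball_{r_2}(x_i)$ for a constant $r_2$. We keep a fixed positive proportion of the indices, chosen so that the $x_i$ are more than $2r_1+r_2$ apart. Then the paths $J_i'$ are disjoint and (ii) holds.

The endpoints of $J_i'$ are close in the plane, but they might be far apart along $P$. The path $J_i'$ runs outside $P$, since it meets $g_iH$. It cuts a bounded open pocket $O_i$ out of the exterior of $P$, and the boundary of $O_i$ consists of $J_i'$ and an arc $J_i$ of $P$.

We claim that the pockets are disjoint. For $i'\ne i$, the union of $g_{i'}H$ with $J'_{i'}\setminus P$ is connected and unbounded, and it avoids $\partial O_i$. So it avoids $O_i$. Thus $O_i$ misses $\partial O_{i'}$, and likewise $O_{i'}$ misses $\partial O_i$. Being connected and distinct, the two pockets are disjoint.

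It follows that the arcs $J_i$ share no edge. There are at least $c|P|$ of them, so at least half have length at most $2/c$. Keep these, and thin them out once more to obtain (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:buds}]
Let $\mathcal P$ be the set of polygons through $x$ that have length $n$ and at most $\varepsilon n$ buds. Put $j:=\lceil\varepsilon n\rceil$. The constants below do not depend on $\varepsilon$.

For $P\in\mathcal P$, take the triples of Lemma~\ref{lem:handles}, and discard the one whose ball contains $x$, if there is one. Choose $j$ of the remaining indices, and replace $J_i$ by $J_i'$ for each of them. The result is a polygon $P'\ni x$ that has all the chosen $g_i$ as buds. Its length and its area differ from those of $P$ by at most $Cj$.

Suppose that $g$ is a bud of $P'$ but not of $P$. Then $gH$ meets one of the chosen balls $\Ball_r(g_i\alpha)$. Either $gL$ meets this ball, or the ball lies in $gH$, in which case $g_i\alpha\in P'\cap gH=g\gamma_0$. In both cases $gL$ passes within $r+\Delta$ of $g_i\alpha$. There are boundedly many such buds for each $i$, so $K(P')\le\varepsilon n+Cj\le Cj$.

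Given $P'$, there are therefore at most $2^{Cj}$ possibilities for the set of chosen $g_i$. There are then at most $C^j$ possibilities for $P$, which agrees with $P'$ outside the chosen balls. For small $\varepsilon$ and large $n$, we conclude that
\[
 \Big(\frac{c}{2\varepsilon}\Big)^j\sum_{P\in\mathcal P}w(P)
 \le\binom{\lfloor cn\rfloor-1}{j}\sum_{P\in\mathcal P}w(P)
 \le C^j\sum_{|n'-n|\le Cj}a_{n'}\le C^j\mu^ne^{o(n)} .
\]
Choose $\varepsilon$ so small that $2C\varepsilon/c\le e^{-2}$. Then $\sum_{P\in\mathcal P}w(P)\le e^{-2\varepsilon n+o(n)}\mu^n$, which proves the proposition.
\end{proof}

\appendix
\section{Hyperbolic Half-planes}\label{app}

\begin{lemma}\label{lem:fit}
\begin{enumerate}[(a)]
\item For any half-planes $H',H''$ there is $g\in\Gamma$ with $gH'\subset H''$.
\item There is $C$ such that, for every half-plane $H''$ and every $y\in\partial H''$, some $g\in\Gamma$ satisfies $gH\subset H''$ and $\dist(g\alpha,y)\le C$.
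\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Gamma$ is a cocompact Fuchsian group, the fixed point pairs of its hyperbolic elements are dense among pairs of ideal points. Choose such an element with attracting point in the open ideal arc of $H''$, and with repelling point outside the closed ideal arc of $H'$. A high power of it gives (a).

For (b), use (a) to map $H$ into $H''$ at positive distance from $\partial H''$. The same $g$ then works for all pairs close to $(H'',y)$. These pairs form the unit tangent bundle of $\HH$, which is compact modulo $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:proj}
Let the half-plane $H'$ be at distance $s>0$ from a line. Its orthogonal projection to the line has diameter $2\operatorname{arsinh}(1/\sinh s)$. The points of $H'$ within distance $r$ of the line lie within a distance of the common perpendicular segment that is bounded in terms of $r$ and $s$.
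\end{lemma}

\begin{proof}
Use Fermi coordinates $(t,u)$, where $t$ is the position of the projection, measured from the common perpendicular, and $u$ is the signed distance from the line. Then $H'=\{\tanh u\ge\tanh s\cosh t\}$. This forces $\cosh t<\coth s$, and both claims follow.
\end{proof}

\begin{thebibliography}{FGW91}\small

\bibitem[Ald93]{Ald93} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.}, 21:248--289, 1993.

\bibitem[AN84]{AN84} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.}, 36:107--143, 1984.

\bibitem[BE12]{BE12} I.~Benjamini and R.~Eldan. Convex hulls in the hyperbolic space. \emph{Geom. Dedicata}, 160:365--371, 2012.

\bibitem[BJ99]{BJ99} P.~Bougerol and T.~Jeulin. Brownian bridge on hyperbolic spaces and on homogeneous trees. \emph{Probab. Theory Related Fields}, 115:95--120, 1999.

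\bibitem[BM14]{BM14} N.~Broutin and J.-F. Marckert. Asymptotics of trees with a prescribed degree sequence and applications. \emph{Random Structures Algorithms}, 44:290--316, 2014. arXiv:1110.5203.

\bibitem[BP21]{BP21} I.~Benjamini and C.~Panagiotis. Hyperbolic self avoiding walk. \emph{Electron. Commun. Probab.}, 26:1--5, 2021.

\bibitem[BR76]{BR76} R.~N. Bhattacharya and R.~Ranga Rao. \emph{Normal Approximation and Asymptotic Expansions}. Wiley, 1976.

\bibitem[CHK15]{CHK15} N.~Curien, B.~Haas and I.~Kortchemski. The CRT is the scaling limit of random dissections. \emph{Random Structures Algorithms}, 47:304--327, 2015.

\bibitem[CM17]{CM17} X.~Chen and G.~Miermont. Long Brownian bridges in hyperbolic spaces converge to Brownian trees. \emph{Electron. J. Probab.}, 22, 2017. arXiv:1609.01907.

\bibitem[DH25]{DH25} M.~Dickson and M.~Heydenreich. Mean-field behaviour of the random connection model on hyperbolic space. arXiv:2505.09025, 2025.

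\bibitem[FGW91]{FGW91} M.~E. Fisher, A.~J. Guttmann and S.~G. Whittington. Two-dimensional lattice vesicles and polygons. \emph{J. Phys. A}, 24:3095--3106, 1991.

\bibitem[GL13]{GL13} S.~Gou\"ezel and S.~P. Lalley. Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46, 2013.

\bibitem[Gou14]{Gou14} S.~Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.}, 27:893--928, 2014.

\bibitem[Gri26]{Gri26} G.~R. Grimmett. On counting polygons in a crystal. arXiv:2601.01128, 2026.

\bibitem[Kes63]{Kes63} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.}, 4:960--969, 1963.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[LSW04]{LSW04} G.~F. Lawler, O.~Schramm and W.~Werner. On the scaling limit of planar self-avoiding walk. \emph{Proc. Sympos. Pure Math.}, 72(2):339--364, 2004.

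\bibitem[Mil76]{Mil76} J.~J. Millson. On the first Betti number of a constant negatively curved manifold. \emph{Ann. of Math.}, 104:235--247, 1976.

\bibitem[MM06]{MM06} J.-F. Marckert and A.~Mokkadem. Limit of normalized quadrangulations: the Brownian map. \emph{Ann. Probab.}, 34:2144--2202, 2006.

\bibitem[MW05]{MW05} N.~Madras and C.~C. Wu. Self-avoiding walks on hyperbolic graphs. \emph{Combin. Probab. Comput.}, 14:523--548, 2005.

\bibitem[MW10]{MW10} N.~Madras and C.~C. Wu. Trees, animals, and percolation on hyperbolic lattices. \emph{Electron. J. Probab.}, 15:2019--2040, 2010.

\bibitem[Pan24]{Pan24} C.~Panagiotis. Self-avoiding walks and polygons on hyperbolic graphs. \emph{J. Graph Theory}, 2024. arXiv:1908.00127.

\bibitem[PSW16]{PSW16} K.~Panagiotou, B.~Stufler and K.~Weller. Scaling limits of random graphs from subcritical classes. \emph{Ann. Probab.}, 44:3291--3334, 2016.

\bibitem[SG96]{SG96} E.~Swierczak and A.~J. Guttmann. Self-avoiding walks and polygons on non-Euclidean lattices. \emph{J. Phys. A}, 29:7485--7500, 1996.

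\bibitem[SY20]{SY20} D.~Stanford and Z.~Yang. Finite-cutoff JT gravity and self-avoiding loops. arXiv:2004.08005, 2020.

\end{thebibliography}

\end{document}
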